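\documentclass[11pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.8cm]{geometry}
\usepackage{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lemma}[theo]{Lemma}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Hy}{\mathbb H}
\newcommand{\VM}{V_{\mathcal M}}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dv}{div}

\title{M\"obius volume and topology of closed manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a closed connected manifold of dimension $n\geq2$. Let $\kappa$ be the
least $k<n$ such that $M$ bounds a manifold made of handles of index at most $k$,
with $\kappa=n$ if there is none. We prove that the M\"obius volume of $M$, the
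infimum of the Li--Yau conformal volume over all conformal classes, equals
$\bigl(1+\frac{\kappa}{4n}+O(\frac{\kappa^2}{n^2})\bigr)\Vol(S^n)$, with explicit
absolute constants. This gives a differentiable sphere theorem with an
asymptotically optimal constant, and answers a question of Jammes. It also shows
that the Friedlander--Nadirashvili invariant is at most $12\pi$ in every dimension,
and tends to $2\pi e$, uniformly in $M$, as $n\to\infty$.
\end{abstract}

\keywords{Conformal volume, first eigenvalue, surgery, minimal submanifolds of
hyperbolic space}

\maketitle

\section{Introduction}

Let $(M^n,g)$ be a closed connected Riemannian manifold with $n\geq2$, let
$\lambda_1(M,g)$ be the first positive eigenvalue of its Laplacian, and let
$\omega_n$ be the volume of the unit $n$-sphere. The bound $\lambda_1\Vol\leq8\pi$
found by J.~Hersch \cite{he70} on $S^2$ was carried over to all conformal classes by
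P.~Li and S.-T.~Yau \cite{ly82} and by A.~El~Soufi and S.~Ilias \cite{esi86}:
\[
\lambda_1(M,g)\Vol(M,g)^{2/n}\leq nV_c(M,[g])^{2/n},\qquad
V_c(M,[g])=\inf_\varphi\sup_\gamma\Vol(\gamma\circ\varphi(M)).
\]
Here $\varphi$ runs over the conformal immersions of $M$ into spheres $S^N$ of any
dimension, and $\gamma$ over the M\"obius group of $S^N$. Minimizing over conformal
classes gives two invariants of the smooth manifold $M$, the invariant of
L.~Friedlander and N.~Nadirashvili \cite{fn99} and the M\"obius volume of P.~Jammes
\cite{ja08}:
\[
\nu(M)=\inf_{C}\sup_{g\in C}\lambda_1(M,g)\Vol(M,g)^{2/n},\qquad
\VM(M)=\inf_CV_c(M,C).
\]
They satisfy
\begin{equation}\label{intro:nu}
n\omega_n^{2/n}\leq\nu(M)\leq n\VM(M)^{2/n}.
\end{equation}

According to Jammes \cite{ja14}, on a compact manifold with non-empty boundary both
invariants take the same value as on the sphere. He points out how little is known
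in the closed case. For surfaces, $\nu=8\pi$ exactly when the Euler characteristic
is even (\cite{gi09}, \cite{pe14}, \cite{km21}). One has $\VM(S^n)=\omega_n$ and
$\VM(\R P^2)=6\pi$ (\cite{ly82}, \cite{esi86}). R.~Petrides (\cite{pe14},
\cite{pe15}) proved that $V_c(M,C)>\omega_n$ except for the round sphere, but this
does not control the infimum over $C$. For general closed manifolds one has the
following bound, whose constant is not explicit when $n\geq3$.

\begin{theo}[\cite{ja08}]\label{intro:ja}
In each dimension $n$, the M\"obius volume of closed manifolds is bounded above by a
constant $c(n)$.
\end{theo}

Jammes also asks in \cite{ja08} whether $\VM(M)=\omega_n$ characterizes the standard
sphere.

In this article we identify the topological quantity that the M\"obius volume
measures. Define $\kappa(M)$ as the least $k\in\{0,\dots,n-1\}$ such that $M$ is
diffeomorphic to the boundary of a compact manifold built from handles of index at
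most $k$. Set $\kappa(M)=n$ if there is no such $k$.

\begin{theo}\label{intro:th1}
Let $M$ be a closed connected manifold of dimension $n\geq2$, and let
$\kappa=\kappa(M)$. Then
\begin{equation}\label{intro:main}
\frac{\kappa}{4(n+6\kappa+7)}\ \leq\ \frac{\VM(M)}{\omega_n}-1\ \leq\
\frac{\kappa}{4n}+\frac{6\kappa^2}{5n^2}.
\end{equation}
\end{theo}

\begin{rema}
Thus $\VM(M)/\omega_n-1$ is comparable to $\kappa/n$ for all closed connected
manifolds, with absolute constants. Moreover $4n(\VM(M)/\omega_n-1)$ differs from
$\kappa$ by at most $13\kappa^2/n$. When $26\kappa^2<n$, the integer nearest to it
is $\kappa(M)$.
\end{rema}

\begin{rema}\label{intro:ex}
If $\kappa(M)<i\leq n/2$, then $H_i(M;\Z_2)=0$. Indeed, for a filling $W$ as in the
definition, both $H_i(W)$ and $H_{i+1}(W,M)\cong H^{n-i}(W)$ vanish. Hence
$\kappa(B\times S^{n-k})=k$ for every closed connected $B$ of dimension $k\leq n/2$.
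\end{rema}

A first consequence is a positive and quantitative answer to Jammes's question.

\begin{cor}\label{intro:cor1}
If $\VM(M)<\bigl(1+\frac1{4n+52}\bigr)\omega_n$, then $M$ is diffeomorphic to $S^n$.
If $M$ is a homotopy sphere of dimension $n\geq7$, the same conclusion holds as soon
as $\VM(M)\leq\frac{41}{40}\omega_n$.
\end{cor}

The example of $S^1\times S^{n-1}$ shows that the first threshold is optimal up to
$O(n^{-2})$. The second statement separates every exotic sphere of dimension at
least $7$ from the standard one by a factor that does not depend on $n$.

The upper bound in \eqref{intro:main} comes from a more precise statement. For
$0\leq k<n$ and $q=n-k$, set
\begin{equation}\label{intro:cnk}
c_{n,k}=\omega_n\,\frac{2\sqrt\pi\,\Gamma(\frac{n+q}2)}
{\Gamma(\frac n2)\Gamma(\frac{q+1}2)}\,\frac{n^{n/2}q^{q/2}}{(n+q)^{(n+q)/2}}.
\end{equation}
This is the largest spherical volume of a M\"obius image of the cylinder
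$\R^k\times S^q$.

\begin{theo}\label{intro:th2}
Let $M$ be a closed connected manifold of dimension $n\geq2$. If $\kappa(M)<n$, then
$\VM(M)\leq c_{n,\kappa(M)}<\sqrt{2\pi/e}\;\omega_n$. In all cases,
\[
\VM(M)<\frac{18}{e^2}\,\omega_n<2.44\,\omega_n.
\]
\end{theo}

So the constant of Theorem~\ref{intro:ja} can be taken to be a fixed multiple of
$\omega_n$. For the first eigenvalue, this gives a Hersch-type bound that depends
neither on the topology nor on the dimension.

\begin{cor}\label{intro:cor2}
Every closed connected manifold of dimension $n\geq2$ satisfies $\nu(M)\leq12\pi$
and
\[
2\pi e<\nu(M)<13^{1/n}\cdot2\pi e.
\]
\end{cor}

The constant $12\pi=\nu(\R P^2)$ is optimal. The equality $\nu(M)=\nu(S^n)$ of
\cite{ja14} can fail on closed manifolds, but we see that it always holds up to
$O(1/n)$.

\begin{rema}
We do not know whether $\VM(M)=c_{n,\kappa(M)}$ when $0<\kappa(M)<n$. The two sides
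of \eqref{intro:main} are asymptotic to each other only as $\kappa/n\to0$.
\end{rema}

For the upper bounds we follow the surgery scheme of \cite{ja08}, with two changes.
First, the handle is joined to the manifold through a slowly varying family of
cones, in the spirit of the bending of M.~Gromov and B.~Lawson \cite{gl80}. The
junction then costs no more than the handle. Second, cobordism classes are
represented by bundles of projective planes with small fibres, as S.~Stolz
\cite{st92} and S.~F\"uhring \cite{fu20} did for positive scalar curvature.

For the lower bound we regard the ambient sphere as the boundary of hyperbolic space
$\Hy^{N+1}$ and fill $M$ by a minimal submanifold, following M.~Anderson
\cite{an82}. J.~Bernstein \cite{be21} showed that the conformal volume of the
boundary controls the entropy of such a submanifold, and J.~Yao \cite{ya22} drew
topological consequences for hypersurfaces. Bernstein and D.~Ketover \cite{bk26} have
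recently used minimal fillings, together with conformal area, to study the Willmore
energy of surfaces. The main new step here is the following curvature estimate. It
holds in every codimension, and its leading coefficient $4n$ is what produces the
sharp constant in \eqref{intro:main}.

\begin{theo}\label{intro:th3}
Let $M^n\subset S^N$, $2\leq n<N$, be a closed connected embedded submanifold with
$\sup_\gamma\Vol(\gamma(M))=(1+\varepsilon)\omega_n$ and $\varepsilon<\frac1{28}$.
Then $M$ is the boundary at infinity of a smooth properly embedded minimal
submanifold $W^{n+1}\subset\Hy^{N+1}$ whose second fundamental form satisfies
\[
|A|^2\leq\frac{4(n+7)\,\varepsilon}{1-28\varepsilon}.
\]
\end{theo}

Such a bound limits the Morse index of a convex function restricted to $W$. This
extends a familiar argument for minimal surfaces with principal curvatures less than
$1$ (see \cite{uh83}, and \cite{se16} for a curvature estimate for minimal discs
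spanning quasicircles).

Section~\ref{conf} deals with the conformal volume of cylinders and cones.
Theorem~\ref{intro:th2} and Corollary~\ref{intro:cor2} are proved in
Section~\ref{surg}. Section~\ref{curv} contains the estimates for minimal
submanifolds. They are applied in Section~\ref{fill} to prove
Theorems~\ref{intro:th3} and~\ref{intro:th1} and Corollary~\ref{intro:cor1}.

\section{Conformal volume of cylinders and cones}\label{conf}

\subsection{Euclidean formulation}
After stereographic projection, the pull-backs of the round metric by M\"obius maps
are the metrics $4h^2(h^2+|x-p|^2)^{-2}|dx|^2$, with $p\in\R^N$ and $h>0$. For an
$n$-dimensional submanifold $X\subset\R^N$ we therefore set
\[
F_X(p,h)=\int_X\Bigl(\frac{2h}{h^2+|x-p|^2}\Bigr)^n,\qquad
V(X)=\sup_{p,h}F_X(p,h).
\]
We use the same notation for measures, the exponent $n$ being understood. The number
$V(X)$ is invariant under similarities and equals $\omega_n$ for planes and round
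spheres. It does not change when $\R^N$ is included in a larger space: a component
$p'$ of $p$ orthogonal to $\R^N$ can be removed by replacing $h^2$ with $h^2+|p'|^2$,
and this increases the integrand.

If $\varphi$ is an immersion and $\psi$ an embedding of a closed manifold, then
$(\varphi,t\psi)$ is an embedding with $V(\varphi,t\psi)\leq(1+O(t^2))V(\varphi)$.
Hence $\VM(M)$ is the infimum of $V$ over the embeddings of $M$ in Euclidean spaces.
We also use this as the definition when $M$ is disconnected.

A \emph{rescaled limit} of a sequence $X_i\subset\R^N$ is a weak limit, along a
subsequence, of the volume measures of $(X_i-p_i)/h_i$ for some $p_i\in\R^N$ and
$h_i>0$. By lower semicontinuity, the rescaled limits $\mu$ of a constant sequence
$X$ satisfy $V(\mu)\leq V(X)$.

\begin{lemma}\label{conf:lim}
Suppose that $\Vol(X_i\cap B)\leq CR^n$ for all $i$ and all balls $B$ of any radius
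$R$. If $V(\mu)\leq v$ for every rescaled limit $\mu$ of $(X_i)$, then
$\limsup V(X_i)\leq v$.
\end{lemma}

\begin{proof}
Rescale so that $F_{X_i}(0,1)\geq V(X_i)-1/i$. By the growth bound, every
subsequence has a further subsequence converging weakly to some $\mu$. The same bound
shows that $\{|x|>R\}$ contributes $O(R^{-n})$ to $F_{X_i}(0,1)$, uniformly in $i$.
So $F_{X_i}(0,1)\to F_\mu(0,1)\leq v$.
\end{proof}

\subsection{Cylinders}
Until the end of Section~\ref{surg}, $n=k+q$ with $k\geq0$ and $q\geq1$. We set
\[
b=2^n\int_{\R^k}\frac{dt}{(1+|t|^2)^n}=2^n\pi^{k/2}\,
\frac{\Gamma(\frac{n+q}2)}{\Gamma(n)}.
\]
By the duplication formula, \eqref{intro:cnk} is equivalent to
\begin{equation}\label{conf:b}
c_{n,k}=b\,\omega_q\,n^{n/2}q^{q/2}(n+q)^{-(n+q)/2}.
\end{equation}
Products with a Euclidean factor are also studied in \cite{be24}, in connection with
entropy.

\begin{lemma}\label{conf:cyl}
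If $X\subset\R^N$ has dimension $q$, then
$V(\R^k\times X)\leq c_{n,k}V(X)/\omega_q$. Equality holds for a round sphere.
\end{lemma}

\begin{proof}
Integration over $\R^k$ gives
$F_{\R^k\times X}(p,h)=b\,h^n\int_X(h^2+r^2)^{-(n+q)/2}$, where we may take
$p\in\R^N$ and $r=|x-p|$. Let $t^2=qh^2/n$. By the arithmetic-geometric mean
inequality,
\[
\frac{h^2+r^2}{h^2+t^2}=\frac k{n+q}+\frac{2q}{n+q}\cdot\frac{t^2+r^2}{2t^2}
\geq\Bigl(\frac{t^2+r^2}{2t^2}\Bigr)^{2q/(n+q)}.
\]
With \eqref{conf:b} this gives
$F_{\R^k\times X}(p,h)\leq c_{n,k}F_X(p,t)/\omega_q$, with equality if $r\equiv t$.
\end{proof}

Let $\ell_q=\omega_q(q/2\pi e)^{q/2}$. Thus $\ell_1=\sqrt{2\pi/e}$, $\ell_2=4/e$ and
$\ell_4=32/(3e^2)$.

\begin{lemma}\label{conf:const}
The sequence $\ell_q$ decreases to $\sqrt2$. The numbers $c_{n,k}$ increase with
$k$, starting from $c_{n,0}=\omega_n$, and
\[
\frac{c_{n,k}}{\omega_n}<\ell_q,\qquad
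\frac{c_{n,k}}{\omega_n}\leq1+\frac k{4n}+\frac{3k^2}{5n^2}.
\]
\end{lemma}

\begin{proof}
The function $\Psi=\Gamma'/\Gamma$ satisfies, for $x>0$, the classical bounds
\[
0<\Psi(x+\tfrac12)-\log x<\frac1{24x^2},\qquad
0<\log x-\Psi(x)<\frac1{2x}+\frac1{12x^2}.
\]
Hence $\ell_q=2\sqrt\pi\,(q/2e)^{q/2}/\Gamma(\frac{q+1}2)$ and
$\phi(x)=\Gamma(x)(e/x)^x$ are decreasing. The limit of $\ell_q$ is given by
Stirling's formula, and
$c_{n,k}/\omega_n=\ell_q\,\phi(\frac{n+q}2)/\phi(\frac n2)<\ell_q$.

Regard $G=\log(c_{n,n-q}/\omega_n)$ as a function of $q\in[1,n]$. Then $G(n)=0$ and
\[
-2G'=\Bigl(\Psi(\tfrac{q+1}2)-\log\tfrac q2\Bigr)
+\Bigl(\log\tfrac{n+q}2-\Psi(\tfrac{n+q}2)\Bigr),
\]
so $0<-G'<\frac1{2(n+q)}+\frac1{8q^2}$. This proves the monotonicity and gives
$G\leq\frac12\log\frac{2n}{n+q}+\frac k{8nq}$. For $k\geq1$ we have $kq\geq n/2$.
With $u=k/n$, it follows that $e^G\leq(1-u/2)^{-1/2}e^{u^2/4}$. The right side is a
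power series $1+u/4+\cdots$ with positive coefficients, and its value at $u=1$ is
less than $1+\frac14+\frac35$.
\end{proof}

\subsection{Cones}
Round cones interpolate between a plane and a cylinder. The next lemma says that
none of them is worse than the cylinder.

\begin{lemma}\label{conf:cone}
Let $k\geq1$, and let $C\subset\R^{q+2}$ be the cone over a round $q$-sphere
$S\subset S^{q+1}$. Then $V(\R^{k-1}\times C)\leq c_{n,k}$.
\end{lemma}

\begin{proof}
Put $s=n+q$. By translation and scaling we may take $p\in\R^{q+2}$ and
$h^2+|p|^2=1$, and by continuity $p\neq0$. Integrating over $\R^{k-1}$ and along the
rays of $C$, we get
\[
F(p,h)=h^n\int_Sg(\langle p,\theta\rangle)\,d\theta,\qquad
g(\tau)=b'\int_0^\infty\frac{r^q\,dr}{(1-2\tau r+r^2)^{(s+1)/2}},
\]
where $b'=2^n\int_{\R^{k-1}}(1+|t|^2)^{-n}dt$. The function $g$ is analytic on
$(-\infty,1)$. Since $1-2\tau r+r^2=(r-\tau)^2+1-\tau^2$,
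\begin{equation}\label{conf:asym}
g(\tau)\sim b\,(1-\tau^2)^{-s/2}\qquad(\tau\to1).
\end{equation}
The Taylor coefficients of $g$ at $0$ are proportional to
$2^j\Gamma(\frac{n+j}2)\Gamma(\frac{q+1+j}2)/j!$, so
$(1-\tau^2)g''=(s+2)\tau g'+n(q+1)g$. With $v=g'/g>0$ and $y=\tau v$, this equation
and its derivative read
\begin{align}
(1-\tau^2)(v'+v^2)&=(s+2)y+n(q+1),\label{conf:ric}\\
(1-\tau^2)(v''+2vv')&=2\tau(v'+v^2)+(s+2)(v+\tau v').\label{conf:ric2}
\end{align}

We first show that $E=v^2/q-v'$ is positive on $[-1,1)$, so that $g^{-1/q}$ is convex
there. At $\tau=-1$ we have $v=n(q+1)/(s+2)$ and $(s+4)v'=v(s+2-2v)$. So $E(-1)$ has
the sign of
\[
n(q+1)(s+2q+4)-q(s+2)^2=k\bigl(n+(q+2)^2\bigr)>0.
\]
At a zero of $E$ in $(-1,1)$, equation \eqref{conf:ric} gives $y>-(q+1)$, and
\eqref{conf:ric}--\eqref{conf:ric2} give $q(1-\tau^2)E'=kv(y+q+2)>0$. So $E$ has no
first zero.

Next, $D=v^2-(n+y)(q+y)$ is positive on $[0,1)$. Indeed $D(0)=\frac q{q+1}E(0)$ by
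\eqref{conf:ric}. At a zero of $D$ we have $(1-\tau^2)v^2=sy+nq$ and
$(1-\tau^2)v'=2y+n$, whence
\[
(1-\tau^2)vD'=(2y+n)(sy+2nq)-(2y+s)(sy+nq)=qk(y+n)>0.
\]

For $0<\tau<1$ define $\sigma(\tau)>0$ by $\sigma^2=\tau^2+q\tau/v=y(q+y)/v^2$. This
function increases because $E>0$, and $\tau^2<\sigma^2<y/(n+y)$ because $D>0$. It is
thus a bijection of $(0,1)$, and we choose $\tau$ with $\sigma(\tau)=|p|$. Note that
$v\sigma<q+y$. Since $g^{-1/q}$ lies above its tangent at $\tau$,
\[
g(\langle p,\theta\rangle)\leq g(\tau)\,q^q\,
\bigl(q+y-v\langle p,\theta\rangle\bigr)^{-q}.
\]
For $|w|<\lambda$, the function
$\sqrt{\lambda^2-|w|^2}/(\lambda-\langle w,\theta\rangle)$ is the conformal factor
of a M\"obius map of $S^{q+1}$. The integral of its $q$-th power over $S$ is
therefore at most $\omega_q$. As $(q+y)^2-v^2\sigma^2=q(q+y)$ and
$q/(q+y)=1-\tau^2/\sigma^2$, we obtain
\[
F(p,h)\leq\omega_qH(\tau,\sigma(\tau)),\qquad
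H(\tau,\sigma)=g(\tau)(1-\sigma^2)^{n/2}(1-\tau^2/\sigma^2)^{q/2}.
\]
Along the curve $\sigma=\sigma(\tau)$ we have $\partial_\tau H=0$ and
$\sigma\,\partial_\sigma\log H=y-n\sigma^2/(1-\sigma^2)>0$. So $H(\tau,\sigma(\tau))$
increases with $\tau$. Finally,
\[
(1-\sigma^2)^{n/2}(\sigma^2-\tau^2)^{q/2}\leq n^{n/2}q^{q/2}s^{-s/2}(1-\tau^2)^{s/2}.
\]
By \eqref{conf:asym} and \eqref{conf:b}, the limit of $\omega_qH(\tau,\sigma(\tau))$
as $\tau\to1$ is at most $c_{n,k}$.
\end{proof}

\section{Surgeries and fibre bundles}\label{surg}

\subsection{Attaching a handle}
We say that $M'$ is obtained from a closed manifold $M^n$ by a \emph{$k$-handle} if
an embedded $S^{k-1}\times B^{q+1}\subset M$ is replaced by $B^k\times S^q$. The
following inequality appears in \cite{ja08} with an unspecified constant in place of
$c_{n,k}$.

\begin{theo}\label{surg:th}
If $M'$ is obtained from $M$ by a $k$-handle with $1\leq k\leq n-1$, then
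\[
\VM(M')\leq\max(\VM(M),c_{n,k}).
\]
\end{theo}

\begin{proof}
We first build a model for the junction. Given $\eta>0$, choose a smooth function
$\alpha$ on $\R$ with $0\leq\alpha'(s)\leq\eta/(1+|s|)$, equal to $0$ for $s\leq0$ and
to $\pi/2$ for large $s$. Define a plane curve $(z(s),r(s))$ by
\[
z'=-\cos\alpha,\qquad r'=\sin\alpha,\qquad r(0)=1,\qquad z=0\text{ for large }s.
\]
Let $\Sigma_\eta=\{(z(s),r(s)\theta):s\in\R,\ \theta\in S^q\}$. Outside a compact set,
this hypersurface of $\R\times\R^{q+1}$ consists of the hyperplane $z=0$ and a
half-cylinder. Since $z$ and $r$ are monotone, a ball of radius $R$ meets the spheres
$\{s=\text{const}\}$ only for $s$ in an interval of length $4R$. It meets each of
them in volume $O(R^q)$. So $Y_\eta=\R^{k-1}\times\Sigma_\eta$ satisfies the growth
bound of Lemma~\ref{conf:lim}, uniformly in $\eta$.

Consider a non-zero rescaled limit of $\Sigma_{\eta_i}$, where $\eta_i\to0$. Up to
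translating the limit, we may assume that $p_i$ is a point of $\Sigma_{\eta_i}$, with
parameter $s_i$. At arclength $t$ from $p_i$, the rescaled profile curve has curvature
at most $\eta_i/(h_i^{-1}+|t+s_i/h_i|)$. After extraction there are two cases.
\begin{itemize}
\item Suppose $h_i$ is bounded or $|s_i|/h_i\to\infty$. Then the profiles converge to
a full line. If $r(s_i)/h_i\to\infty$, the limit is a hyperplane. Otherwise the line
lies in the half-plane $r\geq0$, so it is parallel to the axis and the limit is a
round cylinder.
\item Suppose $h_i\to\infty$ and $s_i/h_i$ is bounded. Then we may take $s_i=0$. The
part $t\leq0$ collapses to the axis and carries no mass in the limit, since $q\geq1$.
The part $t>0$ of the profile converges to a ray starting on the axis, so the limit
is a round cone.
\end{itemize}
Lemmas~\ref{conf:lim}, \ref{conf:cyl} and~\ref{conf:cone} give
$\limsup_{\eta\to0}V(Y_\eta)\leq c_{n,k}$.

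Now fix $\eta$ and an embedding $M\subset\R^N$. Let $X$ be the trace of the surgery,
a cobordism from $M$ to $M'$. Let $D\subset X$ be the core $k$-disc, with
$\partial D\subset M$. After increasing $N$ we extend the embedding to $X$, and we
isotope $D$ so that it meets $M$ orthogonally. An orthonormal trivialization of the
normal bundle of $D$ in $X$ and a neat tubular neighbourhood \cite[ch.~III]{ko07}
give an embedding $e:D\times B^{q+1}(r_0)\to X$. It satisfies
$e^{-1}(M)=\partial D\times B^{q+1}(r_0)$, and $de$ is isometric along
$D\times\{0\}$. Let $z$ be the distance to $\partial D$ in $D$. For small $\delta$,
\[
M_\delta=(M\setminus\operatorname{im}e)\ \cup\
e\bigl(\{(y,\xi):(z(y),\xi)\in\delta\Sigma_\eta\}\bigr)
\]
is a smoothly embedded copy of $M'$.

Near any $p\in D$, choose coordinates on $D$ that are orthonormal at $p$. We take $z$
as last coordinate if $p\in\partial D$, and a positive last coordinate otherwise.
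Then near $p$ the manifold $M_\delta$ is the image of a piece of $\delta Y_\eta$ under
a fixed embedding whose differential at the preimage of $p$ is isometric. In
particular the $M_\delta$ satisfy a uniform growth bound.

Consider a non-zero rescaled limit of $M_{\delta_i}$, where $\delta_i\to0$. We may
take $p_i\in M_{\delta_i}$ and $p_i\to p\in M\cup D$. As $q\geq1$, the volume measures
of $M_\delta$ converge to that of $M$. So if $h_i$ stays away from $0$, the limit is
similar to $M$. If $h_i\to0$ and $p\notin D$, it is a plane. If $h_i\to0$ and
$p\in D$, the rescalings of the fixed embedding converge in $C^1_{\rm loc}$ to a linear
isometry, and the limit is congruent to a rescaled limit of $Y_\eta$. Hence
\[
\VM(M')\leq\limsup_{\delta\to0}V(M_\delta)\leq\max(V(M),\omega_n,V(Y_\eta)).
\]
It remains to let $\eta\to0$ and to take the infimum over the embeddings of $M$.
\end{proof}

\subsection{Cobordism classes}
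The next lemma is essentially contained in \cite[\S3]{ja08}.

\begin{lemma}\label{surg:cob}
Let $M$ be closed and connected, of dimension $n\geq3$. Let $E$ be a non-empty closed
manifold cobordant to $M$, by an oriented cobordism if $M$ is orientable. Then $M$ is
obtained from $E$ by handles of indices between $1$ and $n-1$.
\end{lemma}

\begin{proof}
We may take the cobordism connected, and built on $M$ from handles of indices
$1,\dots,n$ in increasing order \cite[ch.~VII]{ko07}. Let $M_1$ be the level just
above the $1$-handles. Read backwards, the other handles lead from $E$ to $M_1$ and
have indices $1,\dots,n-1$. Each $1$-handle is crossed exactly once by an embedded
circle that avoids the others and has trivial normal bundle. Indeed, either $M_1$ is
orientable, or we can correct the circle by an orientation-reversing loop of $M$.
Attaching $2$-handles along these circles cancels the $1$-handles and leads from
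$M_1$ to $M$. Since $2\leq n-1$, the lemma follows.
\end{proof}

\begin{lemma}\label{surg:fib}
Let $X^q\subset\R^d$ be a closed submanifold invariant under a compact group
$G\subset O(d)$. If $E^n$ is a bundle over a closed manifold $B^k$, with fibre $X$
and structure group $G$, then $\VM(E)\leq c_{n,k}V(X)/\omega_q$.
\end{lemma}

\begin{proof}
Embed $B$ in a Euclidean space, and embed the associated $\R^d$-bundle isometrically
in a trivial bundle over $B$. Let $E_\delta$ be the resulting copy of $E$ with fibres
scaled by $\delta$. Over a trivializing set $U\subset B$, it is the image of
$U\times\delta X$ under $(y,\xi)\mapsto(y,I_y\xi)$, where the $I_y$ are linear
isometric injections. The differential of this map is isometric along $\xi=0$, and
$\Vol(E_\delta)\to0$. As in the proof of Theorem~\ref{surg:th}, the $E_\delta$ satisfy
a uniform growth bound, and their non-zero rescaled limits are congruent to rescaled
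limits of $\R^k\times X$. We conclude by Lemmas~\ref{conf:lim} and~\ref{conf:cyl}.
\end{proof}

We apply this to the Veronese embeddings $\R P^2\subset S^4$ and $\C P^2\subset S^7$.
They are minimal and equivariant under the full isometry groups. A closed minimal
submanifold of a sphere has the largest volume among its M\"obius images
(\cite{ly82}, \cite{esi86}), so
\begin{equation}\label{surg:ver}
V(\R P^2)=6\pi=\tfrac32\,\omega_2,\qquad
V(\C P^2)=\tfrac92\pi^2=\tfrac{27}{16}\,\omega_4.
\end{equation}
We also use two results of cobordism theory.
\begin{enumerate}
\item Every closed oriented manifold of dimension $n\geq4$ is oriented cobordant to
the total space of a $\C P^2$-bundle with structure group $PU(3)\rtimes\Z_2$
\cite[Theorem~1.1]{fu20}.
\item Every closed manifold of dimension $n\geq2$ is cobordant to the total space of
an $\R P^2$-bundle (see the last section of \cite{fu20}, where this is attributed to
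Gschnitzer). The structure group reduces to $SO(3)$ by \cite{ee69}.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{intro:th2}]
If $\kappa(M)=k<n$, then $M$ is obtained from $S^n$ by handles of indices
$1,\dots,k$, since extra $0$-handles can be cancelled. Theorem~\ref{surg:th} and
Lemma~\ref{conf:const} give $\VM(M)\leq c_{n,k}<\ell_1\omega_n$.

Every closed connected surface is obtained from $S^2$ or $\R P^2$ by $1$-handles. So
for $n=2$ we have $\VM(M)\leq\max(6\pi,c_{2,1})=6\pi$.

Let $n\geq3$. If $M$ bounds, in the oriented sense when it is orientable, then
$\kappa(M)<n$ by Lemma~\ref{surg:cob} with $E=S^n$. This is always the case for $n=3$.
Otherwise, take for $E$ the bundle given by (1) if $M$ is orientable, and by (2) if it
is not. By Lemmas~\ref{surg:fib} and~\ref{conf:const} and by \eqref{surg:ver},
$\VM(E)/\omega_n$ is less than $\frac{27}{16}\ell_4=18/e^2$ in the first case, and
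less than $\frac32\ell_2=6/e$ in the second. Since $\ell_1<6/e<18/e^2$,
Lemma~\ref{surg:cob} and Theorem~\ref{surg:th} finish the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{intro:cor2}]
We have $n\omega_n^{2/n}=2\pi e\,\ell_n^{2/n}$, with $1<\ell_n\leq4/e$, and
$(72/e^3)^2<13$. So the two-sided bound follows from \eqref{intro:nu} and
Theorem~\ref{intro:th2}. For $n\geq4$ it gives $\nu(M)<33<12\pi$. For $n=3$ we have
$\VM(M)\leq c_{3,2}=\frac{3\sqrt3}2\pi^2$, so $\nu(M)<27$. For $n=2$ we have
$\VM(M)\leq6\pi$, so $\nu(M)\leq12\pi$.
\end{proof}

\section{Curvature and volume of minimal submanifolds}\label{curv}

\subsection{Pointwise identities}
Let $W$ be a minimal submanifold of dimension $m=n+1$ in hyperbolic space
($c=-1$) or in the unit sphere ($c=1$). Put $a=|A|^2$ and assume $a\leq K$. Fix a
point $P$, and let $\rho=\cosh d(P,\cdot)$ or $\rho=\cos d(P,\cdot)$ respectively. In
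the ambient space, $\bar\nabla^2\rho=-c\rho\,\bar g$ and
$|\bar\nabla\rho|^2=c(1-\rho^2)$. Along $W$, write $\bar\nabla\rho=\nabla\rho+J$ with
$J$ normal, and set $A_J=\langle A,J\rangle$. Then
\begin{equation}\label{curv:rho}
|\nabla\rho|^2=c(1-\rho^2)-|J|^2,\qquad\nabla^2\rho=-c\rho\,g+A_J,\qquad
\nabla J=-A(\nabla\rho,\cdot).
\end{equation}
By the Codazzi equation, $A$ is divergence-free. Hence
$\langle\Delta J,J\rangle=-|A_J|^2$, where $\Delta=\operatorname{tr}\nabla^2$, and
\begin{equation}\label{curv:J}
\tfrac12\Delta|J|^2\geq|\nabla J|^2-K|J|^2.
\end{equation}
The Simons inequality, with the constant of Li--Li \cite{ll92} and Chen--Xu
\cite{cx93}, is $\frac12\Delta a\geq|\nabla A|^2+cma-\frac32a^2$. It gives
\begin{equation}\label{curv:sim}
\tfrac12\Delta a\geq(cm-\tfrac32K)\,a.
\end{equation}
Finally let $S_{jl}=\sum_r\langle A_{jr},A_{lr}\rangle$. This tensor is non-negative
and has trace $a$, and $\dv S=\frac12da$ by the Codazzi equation. Since
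$|\langle S,A_J\rangle|\leq a^{3/2}|J|$, we get
\begin{equation}\label{curv:S}
|\nabla J|^2=S(\nabla\rho,\nabla\rho),\qquad
\bigl|\dv(S\nabla\rho)-\tfrac12\langle\nabla a,\nabla\rho\rangle+c\rho a\bigr|
\leq K\sqrt a\,|J|.
\end{equation}
No factor of $m$ multiplies $K$ in these inequalities. This is why the estimates
below are uniform in the dimension.

We shall also need the following bound. If $T>2$ and $y$ runs over a coset of $2\Z$,
then
\begin{equation}\label{curv:sum}
\sum_{y>T}\frac{y-T}{(y-2)y(y+2)}\geq\frac1{4T}.
\end{equation}
Indeed $\frac8{(y-2)y(y+2)}=\frac1{y-2}-\frac2y+\frac1{y+2}$. Summing by parts twice,
we find that the sum is a quarter of the value at $T$ of the piecewise linear
interpolant of the convex function $1/y$.

\subsection{Hyperbolic space}

\begin{theo}\label{curv:hyp}
Let $W^m$, $m=n+1\geq3$, be a properly embedded minimal submanifold of hyperbolic
space, with $A$, $\nabla A$ and $\nabla^2A$ bounded. Suppose that $|A|^2$ attains its
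maximum $K$ at $P\in W$. Then
\[
\Theta:=\frac m{\omega_n}\int_W(1+|J|^2)\rho^{-n-2}\ \geq\ 1+\frac K{4(n+7K+7)}.
\]
\end{theo}

\begin{proof}
We first write $\Theta-1$ as a sum of weighted integrals of $|J|^2$. We then bound
from below the weighted integrals of $a$, of $|\nabla J|^2$ and of $|J|^2$ in turn.

We may assume $\Theta<\infty$. For $i=2,4,6,\dots$ put $s=n+i$ and
\[
[f]_i=\frac1{Z_i}\int_Wf\rho^{-s},\qquad Z_i=\int_{\Hy^m}\rho^{-s}.
\]
Then $Z_2=\omega_n/m$ and $(s+1)Z_{i+2}=iZ_i$. For bounded continuous $f$, Laplace's
method gives $[f]_i\to f(P)$ as $i\to\infty$. By \eqref{curv:rho},
$\Delta\rho^{-s}=is\,\rho^{-s}-s(s+1)(1+|J|^2)\rho^{-s-2}$, so
\begin{equation}\label{curv:rec}
[f]_i=[(1+|J|^2)f]_{i+2}+\frac{[\Delta f]_i}{is}.
\end{equation}
We use this for $f=1$ and $f=a$ with $i\geq2$, and for $f=|J|^2$ with $i\geq4$. As
$|J|\leq\rho$ and $|\nabla\rho|\leq\rho$, the vector fields in all our integrations by
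parts are $O(\rho^{-n-2})$, and so are their divergences. They are thus integrable on
the complete manifold $W$, and there are no boundary terms.

Set $a_i=[a]_i$ and $j_i=[|J|^2]_i$. Taking $f=1$ in \eqref{curv:rec} gives
\begin{equation}\label{curv:theta}
\Theta=[1]_2+j_2=1+\sum_{i\geq2}j_i.
\end{equation}

Next take $f=a$. By \eqref{curv:sim}, $is\,a_{i+2}\leq(is+2m+3K)a_i$. Let
$b_i=(s-2)a_i/i$, so that $b_i\to K$. Since $is+2m=(i+2)(s-2)+6$ and $s-2\geq i$, we
get $b_{i+2}\leq\bigl(1+\frac{3K+6}{i(i+2)}\bigr)b_i$. Iterating,
\begin{equation}\label{curv:b}
b_i\geq Ke^{-L'/i}\geq K(1-L'/i)_+,\qquad L'=\tfrac32K+3.
\end{equation}

Now let $i\geq4$. By \eqref{curv:S} and two integrations by parts,
\begin{align*}
(s-1)\int|\nabla J|^2\rho^{-s}&=\int\rho^{1-s}\dv(S\nabla\rho)\\
&\geq\int\Bigl(a+\frac{\Delta a}{2(s-2)}\Bigr)\rho^{2-s}-K\int\sqrt a\,|J|\rho^{1-s}.
\end{align*}
We insert \eqref{curv:sim} and the inequality
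$2\rho\sqrt a\,|J|\leq a\rho^2/(s-2)+(s-1)|J|^2$. With $L=2K+3$, this yields
\[
\int|\nabla J|^2\rho^{-s}\geq\frac{i-L}{(s-1)(s-2)}\int a\rho^{2-s}
-\frac K2\int|J|^2\rho^{-s}.
\]
Since $(i-2)Z_{i-2}=(s-1)Z_i$, this means that
$[|\nabla J|^2]_i\geq\frac{(i-L)\,b_{i-2}}{(s-2)(s-4)}-\frac K2j_i$.

Finally take $f=|J|^2$ in \eqref{curv:rec}. Using \eqref{curv:J}, we obtain
\begin{equation}\label{curv:j}
j_i-j_{i+2}+\frac{3K}{is}\,j_i\geq\frac{2(1-L/i)\,b_{i-2}}{s(s-2)(s-4)}.
\end{equation}
Multiply by $w_i=(i-L)_+$, noting that $w_2=0$, and sum over $4\leq i\leq I$. On the
left, the last term $-w_Ij_{I+2}$ is non-positive. The coefficient of $j_i$ for
$i\leq I$ is
\[
w_i-w_{i-2}+\frac{3Kw_i}{i(n+i)}\leq2+\frac{3K}{n+4L},
\]
because $i(n+i)-(n+4L)(i-L)=(i-2L)^2+nL$. On the right, \eqref{curv:b} and
$w_i\leq i-2$ give
\[
w_i(1-L/i)\,b_{i-2}\geq K(i-2L-L')_+=K(s-2-T)_+,\qquad T=n+\tfrac{11}2K+7.
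\]
Let $I\to\infty$ and use \eqref{curv:sum} with $y=s-2$. As $n+4L\geq T$, it follows
from \eqref{curv:theta} that
\[
\Bigl(2+\frac{3K}T\Bigr)(\Theta-1)\geq\frac K{2T}.
\]
Hence $\Theta-1\geq K/(4T+6K)$, which is the claim.
\end{proof}

\subsection{The sphere}
To exclude singularities we need a volume gap for minimal submanifolds of spheres. A
gap depending on the dimension is due to Cheng, Li and Yau \cite{cly84}; see
\cite{gl26} for recent work. We need an absolute constant, and the preceding argument
provides one.

\begin{lemma}\label{curv:sph}
Let $W^m$, $m\geq2$, be a closed embedded minimal submanifold of a unit sphere with
$A\not\equiv0$. Then $\Vol(W)>\frac{29}{28}\,\omega_m$.
\end{lemma}

\begin{proof}
Let $a$ attain its maximum $K$ at $P$. Then $L'=\frac32K-m\geq0$ by
\eqref{curv:sim}. For $i=1,3,5,\dots$ put $[f]_i=Z_i^{-1}\int_Wf\rho_+^i$, where
$Z_i=\int_{S^m}\rho_+^i$, and define $a_i$ and $j_i$ as before. For $i\geq3$ we have
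$(n+i)Z_i=(i-1)Z_{i-2}$, and \eqref{curv:rho} gives
\[
[(1-|J|^2)f]_{i-2}=[f]_i+\frac{[\Delta f]_i}{i(n+i)}.
\]
For $f=1$ we get $[1]_1=1+\sum j_i$. For $f=a$ we get
$a_{i-2}\geq\bigl(1-\frac{2L'}{i(i-2)}\bigr)a_i$, and hence
$a_{i+2}\geq K(1-L'/i)_+$. By \eqref{curv:S},
\begin{align*}
(i+1)\int|\nabla J|^2\rho_+^i&=-\int\rho_+^{i+1}\dv(S\nabla\rho)\\
&\geq\int\Bigl(a+\frac{\Delta a}{2(i+2)}\Bigr)\rho_+^{i+2}
-K\int\sqrt a\,|J|\rho_+^{i+1}.
\end{align*}
With \eqref{curv:sim} and $2\rho\sqrt a\,|J|\leq a\rho^2/(i+1)+(i+1)|J|^2$, this gives
$[|\nabla J|^2]_i\geq\frac{(1-2K/i)\,a_{i+2}}{n+i+2}-\frac K2j_i$. Taking $f=|J|^2$, we
obtain for $i\geq3$
\[
j_{i-2}-j_i+\frac{3K}{i^2}\,j_i\geq\frac{2(1-2K/i)\,a_{i+2}}{i(n+i)(n+i+2)}.
\]
Multiply by $(i-2K)_+$, which vanishes for $i=1$, and sum. On the left, each $j_i$
has coefficient at most $2+\frac38$. With $y=i+m$, the terms on the right are at least
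$2K(y-\frac{11}2K)_+/\bigl((y-2)y(y+2)\bigr)$. By \eqref{curv:sum},
$\frac{19}8\sum j_i\geq\frac1{11}$. So $[1]_1\geq1+\frac8{209}>\frac{29}{28}$.

It remains to check that $\omega_m[1]_1\leq\Vol(W)$. Define $\psi$ on $[0,1]$ by
$\psi(\cos r)=(\sin r)^{-m}\int_0^r\sin^{m-1}t\,dt$. Then
$(1-\rho^2)\psi'=m\rho\psi-1\leq0$, and
\[
\dv\bigl((\psi(0)-\psi(\rho))\nabla\rho\bigr)=1-m\psi(0)\rho+\psi'|J|^2
\leq1-m\psi(0)\rho.
\]
Integration over $\{\rho>0\}$ gives $m\psi(0)\int\rho_+\leq\Vol\{\rho>0\}$. The same
holds for $-\rho$, and $\int_W\rho=0$. So $2m\psi(0)\int\rho_+\leq\Vol(W)$. This is the
required inequality, since $2m\psi(0)=\omega_m/Z_1$.
\end{proof}

\section{Minimal fillings and the lower bound}\label{fill}

\subsection{Construction of the filling}
We use the model $\Hy^{N+1}=\{(x,t):x\in\R^N,\ t>0\}$, in which $M$ is a compact
submanifold of $\R^N$ with $V(M)=(1+\varepsilon)\omega_n$. The existence of fillings
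and their behaviour at infinity go back to Anderson \cite{an82} and Lin \cite{li89}.
We give the short argument needed here. For flat chains modulo $2$ and varifolds we
refer to \cite{fe69}, \cite{al72} and \cite{si83}.

\begin{proof}[Proof of Theorem~\ref{intro:th3}]
Let $m=n+1$. For small $\delta>0$, let $T_\delta$ be a rectifiable $m$-chain modulo
$2$ of least hyperbolic mass with boundary $M\times\{\delta\}$. It lies in the convex
hull of its boundary, hence in a Euclidean bounded set independent of $\delta$. For
the same reason, its points satisfy $|x-y|^2+t^2\geq d(y,M)^2$ for all $y\in\R^N$.
Taking $y=x$ gives $d(x,M)\leq t$. Let $r_0>0$ be smaller than the reach of $M$.
Taking $y$ at distance $r_0$ from $M$ on the normal ray through $x$, we get
\begin{equation}\label{fill:hull}
d(x,M)\leq t^2/r_0\qquad\text{on }\operatorname{spt}T_\delta\cap\{t<r_0\}.
\end{equation}

Fix $x_0\in M$, and consider the hemisphere
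$\{(x_0+v,t):v\perp T_{x_0}M,\ |v|^2+t^2=r_0^2/4\}$. It meets $M\times[\delta,r_0]$
transversally in one point. The sum of $T_\delta$, of this cylinder and of a cone in
$\{t=r_0\}$ is a cycle modulo $2$. So $T_\delta$ meets the hemisphere. By
\eqref{fill:hull}, it does so in a fixed compact subset of $\Hy^{N+1}$.

Let $Y$ be a smooth vector field. Compare $T_\delta$ with its image under the flow of
$Y$, completed by the strip swept out by the boundary. This gives
$\int_{T_\delta}\dv Y\leq\int_{\partial T_\delta}|Y|$, where $\dv$ is the tangential
divergence. Fix $P=(p,h)$, so that $\rho=(|x-p|^2+h^2+t^2)/2ht$, and take
$Y=\rho^{-m}\bar\nabla\rho$. Then $\dv Y=m(1+|J|^2)\rho^{-n-2}$ and
$|Y|\leq\rho^{-n}$, so
\begin{equation}\label{fill:mass}
m\int_{T_\delta}(1+|J|^2)\rho^{-n-2}\leq
\int_M\Bigl(\frac{2h}{|x-p|^2+h^2+\delta^2}\Bigr)^n\leq(1+\varepsilon)\omega_n.
\end{equation}
In particular the masses are locally bounded. By Allard's compactness theorem, a
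subsequence converges as $\delta\to0$ to a stationary integral varifold $W$. It is
non-zero by the monotonicity formula and the previous paragraph. It satisfies
\eqref{fill:hull}, and \eqref{fill:mass} for every $P$.

We next show that $W$ is smooth. Identity \eqref{curv:rec} with $f=1$ uses only
stationarity. So the density of $W$ at $P$ is
$\lim[1]_i\leq[1]_2\leq1+\varepsilon<\frac{29}{28}$. If it exceeded $1$ at some point,
there would be a stationary integral cone in a Euclidean space with density in
$(1,\frac{29}{28})$. Choose such a cone $C$ of least dimension. This dimension is not
$1$, where densities are half-integers. The tangent cones of $C$ away from the vertex
split off a line, and their density is at most that of $C$. By the choice of $C$ it
equals $1$. By Allard's regularity theorem, the link of $C$ is then a smooth embedded
minimal submanifold of multiplicity one. It is not totally geodesic, since the density
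is not an integer. In particular it has dimension at least $2$, and this contradicts
Lemma~\ref{curv:sph}. So $W$ has density $1$ on its support, and is a smooth properly
embedded submanifold.

To describe $W$ at infinity, let $x_i\in M$ and $t_i\to0$, and apply to $W$ the
isometries $(x,t)\mapsto(x-x_i,t)/t_i$. By \eqref{fill:hull}, any subsequential limit
is supported in a vertical totally geodesic $\Hy^m$. By the constancy theorem and
\eqref{fill:mass}, its multiplicity is $0$ or $1$. By Allard's theorem the convergence
is smooth. Hence $A$ and its derivatives tend to $0$ at infinity. Moreover, if $\pi$
is the nearest-point projection to $M$ and $t_0$ is small, the map
\begin{equation}\label{fill:end}
W\cap\{t<t_0\}\to M\times(0,t_0),\qquad(x,t)\mapsto(\pi(x),t)
\end{equation}
is an injective local diffeomorphism. It is proper. Its domain is non-empty, because
$\Delta\rho=m\rho$ prevents $W$ from being compact. As $M$ is connected,
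\eqref{fill:end} is a diffeomorphism.

Thus $|A|^2$ attains its maximum $K$. Theorem~\ref{curv:hyp} and \eqref{fill:mass}
give $K\leq4\varepsilon(n+7K+7)$, which is the stated bound.
\end{proof}

\subsection{Handles of the filling}

\begin{proof}[Proof of Theorem~\ref{intro:th1}]
The upper bound follows from Theorem~\ref{intro:th2} and Lemma~\ref{conf:const}. For
$\kappa=n$ we use $18/e^2<1+\frac14+\frac65$.

Suppose that the lower bound fails. Then $\kappa\geq1$, and $M$ has an embedding with
$V(M)=(1+\varepsilon)\omega_n$ and
$\varepsilon<\frac\kappa{4(n+6\kappa+7)}<\frac1{28}$. The filling $W$ constructed above
satisfies
\begin{equation}\label{fill:A}
|A|^2<\frac{(n+7)\kappa}{n+7-\kappa}\leq\frac{m\kappa}{m-\kappa}.
\end{equation}
By \eqref{fill:end}, $W_0=W\cap\{t\geq t_0/2\}$ is a compact manifold with boundary
diffeomorphic to $M$. The function $f=1/t$ is constant and maximal on $\partial W_0$,
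and has no critical point there.

In hyperbolic space, $\bar\nabla^2f=f\bar g$ and $|\bar\nabla f|=f$. At a critical
point of $f|_W$, the vector $\xi=\bar\nabla f/f$ is therefore a unit normal, and
\[
\nabla^2f=f\,(g+A_\xi).
\]
Suppose this form had $\kappa$ non-positive eigenvalues. Then $A_\xi$ would have
$\kappa$ eigenvalues at most $-1$. As it is trace-free, the other $m-\kappa$
eigenvalues would have sum at least $\kappa$. So
\[
|A|^2\geq\kappa+\frac{\kappa^2}{m-\kappa}=\frac{m\kappa}{m-\kappa},
\]
contrary to \eqref{fill:A}. Thus $\nabla^2f$ has at least $m-\kappa+1$ positive
eigenvalues on the compact critical set of $f$, and hence on a neighbourhood of it.

Choose a Morse function on $W_0$ that equals $f$ near $\partial W_0$ and is
sufficiently $C^2$-close to $f$. Its critical points have index at most $\kappa-1$. So
$W_0$ is built from handles of index at most $\kappa-1$. This contradicts the
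definition of $\kappa(M)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{intro:cor1}]
The lower bound in \eqref{intro:main} increases with $\kappa$ and equals
$\frac1{4n+52}$ for $\kappa=1$. So the first assumption forces $\kappa(M)=0$, which
means that $M$ bounds a ball.

For $\kappa>n/2$ the lower bound exceeds $\frac n{32n+56}$, which is at least
$\frac1{40}$ when $n\geq7$. So under the second assumption, the homotopy sphere $M$
bounds a manifold $W$ with handles of index at most $k\leq n/2$. The dual handles have
index at least $n+1-k>k$, so the pair $(W,M)$ is $k$-connected. Hence $W$ is
$k$-connected. Since it has the homotopy type of a complex of dimension at most $k$,
it is contractible. By the $h$-cobordism theorem $W$ is a ball, and $M$ is
diffeomorphic to $S^n$.
\end{proof}

\end{document}
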